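\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newtheorem*{notation}{Notational remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\de}{\mathrm d}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Wigner matrices with hard walls: the lower tail of the extreme eigenvalues for log-concave entries}
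\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the probability that the spectrum of an $N\times N$ Wigner matrix stays behind a wall placed inside the support of the semicircle law. Its decay rate at speed $N^2$ is classical for Gaussian entries, where the eigenvalues form a log-gas. We compute the rate for every log-concave law of the entries and every position of the wall, i) for the largest eigenvalue and ii) for the spectral radius. It is the minimum of a function of one variable, in which the law appears only through the entropy cost of lowering its variance. The pulled-to-pushed transition is of third order, with a universal coefficient. Following Cunden, Facchi, Ligab\`o and Vivo, we obtain the rate as the work done against the pressure on the walls. We compute the pressure without a joint eigenvalue density, by showing that the entries and the spectrum act on each other through a linear force.
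\end{abstract}

\section{Introduction and statement of results}

The typical behaviour of the extreme eigenvalues of a Wigner matrix does not depend on the law of the entries. Their large deviations do. A deviation outwards needs only one eigenvalue to move, and is now well understood. A deviation inwards displaces a positive fraction of the spectrum, and much less is known about it. This paper determines the cost of the inward deviation when the entries are log-concave.

Let $E$ be the set of pairs $e=\{i,j\}$ with $1\le i<j\le N$, and put $n=|E|$. Given independent variables $(\xi_e)_{e\in E}$ with common law $\nu$, define the real symmetric matrix
\begin{equation}\label{eq:X}
X_{ij}=X_{ji}=\xi_{\{i,j\}}/\sqrt N,\qquad X_{ii}=0 .
\end{equation}
Other diagonals are treated in Remark~\ref{rmk:diag}.

\begin{assumption}\label{ass}
The law $\nu$ has a log-concave density, mean $0$ and variance $1$.
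\end{assumption}

The uniform, exponential, Laplace and logistic laws are examples, after normalisation. We assume neither smoothness nor symmetry.

\begin{notation}
We write $\tau=N^{-1}\Tr$ for the normalised trace, $\|\cdot\|$ for the operator norm, $\KL(\lambda\|\nu)$ for relative entropy and $T_j$ for the Chebyshev polynomials. The number of walls $k\in\{1,2\}$ is fixed throughout and is usually left out of the notation.
\end{notation}

\subsection{Formulation of the problem}

For $R>0$ let $I_R=(-\infty,R]$ if $k=1$, and $I_R=[-R,R]$ if $k=2$. The problem is to show that the limit
\begin{equation}\label{eq:problem}
F(R)=-\lim_{N\to\infty}\frac1{N^2}\log\Pr\big(\operatorname{spec}X\subset I_R\big)
\end{equation}
exists, and to find it. The event is $\lambda_{\max}(X)\le R$ for one wall and $\|X\|\le R$ for two. Since $\|X\|\to2$ \cite{BY}, the walls are idle when $R>2$ (\emph{pulled phase}). The question concerns $R<2$ (\emph{pushed phase}).

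\subsection{Extreme eigenvalues of random matrices with hard walls}

\subsubsection{Invariant ensembles}
For Gaussian matrices, the large deviation principle of Ben Arous and Guionnet \cite{BG} turns \eqref{eq:problem} into a constrained equilibrium problem, which Dean and Majumdar solved \cite{DM}. The rate vanishes cubically at the edge; see \cite{MS} for a review and \cite{WZ} for recent work on $\beta$-ensembles.

Cunden, Facchi, Ligab\`o and Vivo \cite{CFLV} treated general symmetric, strictly convex potentials. They wrote the pushed density as $P_R(x)/\big(\pi\sqrt{R^2-x^2}\big)$, expanded $P_R$ in Chebyshev polynomials, and proved that
\begin{equation}\label{eq:CFLV}
F(R)=\frac12\int_R^{R_\star}\frac{P_r(r)^2}{r}\,\de r ,
\end{equation}
where $R_\star$ is the unperturbed edge. They interpret this as the work done against the pressure of the gas as the walls move in. That interpretation is our starting point.

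\subsubsection{Wigner matrices}
The results above rest on the joint density of the eigenvalues, which is unavailable for non-Gaussian entries. The upper tail of $\lambda_{\max}$ has nevertheless been found at speed $N$ for sub-Gaussian entries \cite{GH,AGH,CDG}. For tails heavier than Gaussian, Bordenave and Caputo \cite{BC} proved a large deviation principle for the spectral measure, at a speed below $N^2$.

At speed $N^2$, concentration of measure bounds the probability in \eqref{eq:problem} by $e^{-cN^2}$ for bounded or log-Sobolev entries \cite{GZ}, but does not give the rate. The estimates of \cite{EX} concern deviations only slightly larger than $N^{-2/3}$. Large deviations at speed $N^2$ for light-tailed Wigner matrices are a long-standing open problem, for which we refer to the survey \cite{G}. To our knowledge, a nonzero limit \eqref{eq:problem} has not been computed for any non-Gaussian law.

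\subsection{Beyond invariance: log-concave entries}

Let $\fm=(-\infty,0]$ if $k=1$, and $\fm=\{0\}$ if $k=2$. The cost of lowering the variance of an entry to $s>0$ is
\begin{equation}\label{eq:Lambda}
\Lambda(s)=\inf\Big\{\KL(\lambda\|\nu):\ \Var\lambda\le s,\ \int x\,\de\lambda\in\fm\Big\}.
\end{equation}
A negative mean is allowed for $k=1$ because it only creates one large negative eigenvalue. The spectrum contributes three explicit functions of $t\in[0,1]$. With $q=1+t-t^2$, they are
\[
\renewcommand{\arraystretch}{1.6}
\begin{array}{c|c|c|c}
 & a(t) & b(t) & \psi(t)\\ \hline
k=1 & (1-t)^2(1+t) & q/(1+t)^2 & \frac12\log q+\frac12(1-t)^2-\frac14(1-t^2)\\
k=2 & (1-t)^2 & (2-t)/4 & \frac12\log(2-t)-\frac14(1-t^2)
\end{array}
\]

\begin{theorem}\label{thm:rate}
Under Assumption~\ref{ass}, for $k=1,2$ and every $R>0$, the limit \eqref{eq:problem} exists and
\begin{equation}\label{eq:rate}
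F(R)=\frac12\min_{0\le t\le1}\Big[\Lambda\big(R^2b(t)\big)+\psi(t)\Big].
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:third}
The minimiser $t(R)$ in \eqref{eq:rate} is unique, and $t(R)<1$ exactly when $R<2$. For $R\ge2$ we have $F(R)=0$, and for $R<2$,
\begin{equation}\label{eq:work}
F(R)=\frac12\int_R^2\frac{a(t(r))}{r}\,\de r>0 .
\end{equation}
The transition is of third order, with a coefficient independent of $\nu$:
\begin{equation}\label{eq:cubic}
F(R)=\frac{k}{24}(2-R)^3+O\big((2-R)^4\big),\qquad R\uparrow2 .
\end{equation}
\end{theorem}

\begin{example}\label{ex}
Let $\nu$ be symmetric and $k=2$. For $\alpha\ge0$ let $\lambda_\alpha\propto e^{-\alpha x^2/2}\nu$, let $s$ be its variance, and put $p=\sqrt{\alpha s}$. By Lemmas~\ref{lem:tilt} and~\ref{lem:equil} below, the graph of $F$ is the curve
\[
R^2=\frac{4s}{1+p},\qquad 2F=\KL(\lambda_\alpha\|\nu)+\frac12\log(1+p)-\frac p2+\frac{p^2}4 .
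\]
For the uniform law, $\lambda_\alpha$ is a truncated Gaussian, and $F$ gives the exponential volume of the intersection of a cube with an operator-norm ball. For the Gaussian law, $t=R^2/4$ and $2F=t-\frac14t^2-\frac12\log t-\frac34$. After rescaling, this is the formula of \cite{DM}.
\end{example}

\begin{remark}\label{rmk:diag}
Add to $X$ an independent diagonal matrix $\Delta$ with i.i.d.\ entries $\zeta_i/\sqrt N$.
\begin{itemize}
\item[i)] If the $\zeta_i$ are bounded, the rate is unchanged, because $F$ is continuous.
\item[ii)] If $k=2$ and $\nu$ is symmetric, the rate is unchanged for any law of the $\zeta_i$. Anderson's inequality gives the upper bound. Restricting all $\zeta_i$ to a bounded set, at cost $e^{-O(N)}$, gives the lower bound.
\item[iii)] If $k=1$ and $\zeta_i\sim\mathcal N(0,\sigma^2)$, the rate at $R\in\R$ is $\inf_{r>0}\big[F(r)+(r-R)_+^2/2\sigma^2\big]$. For the lower bound, force every $\Delta_{ii}\le-(r-R)_+$. For the upper bound, note that the probability given $\Delta$ is a symmetric log-concave function of the $\Delta_{ii}$. It can only increase when each is replaced by their average, which has law $\mathcal N(0,\sigma^2/N^2)$.
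\end{itemize}
For the GOE at $R=0$, the optimum in iii) is at $t=1/3$ and yields the known value $\frac14\log3$ \cite{DM}.
\end{remark}

\begin{remark}
Log-concavity is essential to the proof. We do not settle \eqref{eq:problem} for other laws, such as random signs, and we do not prove a large deviation principle for the whole spectral measure.
\end{remark}

\subsection{Order parameter of the transition}

Here is an informal account of the proof. A Wigner matrix has no energy functional on spectral densities to minimise. The pressure $-2F'(R)$ still makes sense, since it is the mean force on the walls.

Each entry feels one force from its own law and another from the walls. We show that the walls act on an entry like a spring of some stiffness $\alpha$. Likewise, the law of the entries acts on the spectrum like a spring of some stiffness $\gamma$. If $s$ is the variance of an entry, equipartition gives $(\alpha+\gamma)s=1$.

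The spectrum is therefore that of a log-gas in a quadratic potential. For $k=2$ this means $P_R(x)=1-tT_2(x/R)$, so that $a(t)=P_R(R)^2$. Thus \eqref{eq:work} is \eqref{eq:CFLV}, for a potential that changes as the walls move. The pressure $a(t(R))/R=\alpha s/R$ is the order parameter.

Several ingredients come from earlier work. Langevin dynamics was applied to convex matrix models in \cite{GS}, and has recently been used to compute the free energy of orthogonally invariant spin glasses \cite{FMWW}. Relations like $(\alpha+\gamma)s=1$ appear in the expectation consistent approximation \cite{OW}. We also use the covariance formula of Helffer and Sj\"ostrand \cite{HS}, and the vanishing of certain Boolean cumulants of free variables \cite{FMNS}.

\subsection{Outline of the paper}
Section~\ref{sec:var} analyses the minimisation \eqref{eq:rate}. Section~\ref{sec:soft} softens the walls and smooths $\nu$, with errors uniform in $N$. Section~\ref{sec:dec} proves the decoupling of entries and spectrum. Section~\ref{sec:proof} computes the pressure and proves both theorems. Two lemmas are proved in the Appendix.

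\section{Variational approach to the equilibrium of entries and spectrum}\label{sec:var}

Differentiation shows that $b$ and $a/b$ decrease strictly on $[0,1]$. For $k=1$, for instance,
\[
b'=-\frac{1+3t}{(1+t)^3},\qquad \Big(\log\frac ab\Big)'=-\frac{t(2-t)(1+3t)}{(1-t^2)q}.
\]
In both cases $\psi'=ab'/2b$, $b(1)=1/4$ and $a(1)=\psi(1)=0$. Define $\chi$ on $(0,b(0)]$ by $\chi(y)=0$ for $y\le1/4$ and $\chi(b(t))=a(t)/b(t)$. Then $\chi$ is continuous, and strictly increasing where it is positive. The function $\Psi(y)=\frac12\int_0^y\chi$ is convex, and $\psi=\Psi\circ b$.

The function $\Lambda$ is nonincreasing and vanishes for $s\ge1$. Moreover
\begin{equation}\label{eq:Llow}
\Lambda(s)\ge c(1-s)^2\qquad(0<s\le1).
\end{equation}
To see this, let $Z=(x-y)^2/2$. Under $\nu\otimes\nu$ we have $\log\E e^{-\theta Z}\le-\theta+\frac12\theta^2\E Z^2$ for $\theta\geq 0$. The entropy inequality gives $2\KL(\lambda\|\nu)\ge\theta(1-\Var\lambda)-\frac12\theta^2\E Z^2$, and we optimise in $\theta$.

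Until Section~\ref{sec:proof}, $F$ denotes the right side of \eqref{eq:rate}. Equivalently,
\[
2F(R)=\inf_{0<y\le b(0)}\big[\Lambda(R^2y)+\Psi(y)\big].
\]
Call $(\alpha,s)$ an \emph{equilibrium at $R$} if $\alpha\ge0$, $0<s\le\min\{1,R^2b(0)\}$, and
\begin{align}
\Lambda(s')&\ge\Lambda(s)-\tfrac\alpha2(s'-s)\quad\text{for all }s'>0,\label{eq:E1}\\
\alpha R^2&=\chi(s/R^2).\label{eq:E2}
\end{align}

\begin{lemma}\label{lem:tilt}
Suppose that the probability measure
\begin{equation}\label{eq:tilt}
\lambda=Z^{-1}e^{-hx-\alpha(x-m)^2/2}\,\nu,\qquad\alpha\ge0,
\end{equation}
has mean $m\in\fm$ and variance $s$. If $k=1$, suppose also that $h\ge0$ and $hm=0$. Then $s\le1$, $\Lambda(s)=\KL(\lambda\|\nu)$, and \eqref{eq:E1} holds.
\end{lemma}

\begin{proof}
Let $\lambda'$ have finite variance and mean $m'\in\fm$. Then
\[
\KL(\lambda'\|\nu)+\tfrac\alpha2\Var\lambda'=\Big[\KL(\lambda'\|\lambda)-\tfrac\alpha2(m'-m)^2\Big]-hm'-\log Z .
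\]
If $\alpha>0$, then $\lambda$ is $\alpha$-strongly log-concave, so $\log\int e^{\theta(x-m)}\de\lambda\le\theta^2/2\alpha$. Hence the bracket is nonnegative. Also $-hm'\ge0$, and both terms vanish at $\lambda'=\lambda$. So $\lambda$ minimises the left side, which gives the last two claims. Comparison with $\lambda'=\nu$ gives $s\le1$ if $\alpha>0$, and $\lambda=\nu$ if $\alpha=0$.
\end{proof}

\begin{lemma}\label{lem:equil}
There is at most one equilibrium $(\alpha(R),s(R))$ at each $R$, and $\alpha(R)=0$ exactly when $R\ge2$. If it exists, the minimiser in \eqref{eq:rate} is unique, with $b(t(R))=\max\{1/4,s/R^2\}$ and $a(t(R))=\alpha s$. If it exists for every $R$, then
\[
2F(R)=\int_R^\infty\alpha(r)s(r)\,\frac{\de r}r .
\]
\end{lemma}

\begin{proof}
If $\alpha=0$, then \eqref{eq:E1} and \eqref{eq:Llow} force $s=1$, and \eqref{eq:E2} gives $R\ge2$. Conversely, $R\ge2$ gives $s/R^2\le1/4$, so $\alpha=0$.

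Let $(\alpha,s)$ and $(\alpha',s')$ be equilibria at $R$ and $R'\le R$, and suppose that $s'>s$. Condition \eqref{eq:E1} gives $\alpha'\le\alpha$. Therefore $\chi(s'/R'^2)\le\chi(s/R^2)$, although $s'/R'^2>s/R^2$. Both values must be zero, so $\alpha=0$ and $s=1\ge s'$, a contradiction. Thus the equilibrium is unique and $s(R)$ is nondecreasing.

Put $y=s/R^2$. Adding \eqref{eq:E1} to the tangent inequality for $\Psi$ at $y$ gives, for all $R'$ and $y'$,
\[
\Lambda(R'^2y')+\Psi(y')\ge\Lambda(s)+\Psi(y)+\tfrac\alpha2\,y'(R^2-R'^2).
\]
With $R'=R$, this shows that $y$ is a minimiser. For $R<2$ it is the only one, by strict convexity of $\Psi$ on $[1/4,b(0)]$. For $R\ge2$, the value $0$ in \eqref{eq:rate} is attained only at $t=1$.

Finally, use the inequality in both directions between equilibria at $R$ and $R'$:
\[
\alpha y'(R^2-R'^2)\le4\big(F(R')-F(R)\big)\le\alpha'y(R^2-R'^2).
\]
So $F$ is locally Lipschitz. At each continuity point of the monotone function $s$, we obtain $2F'(R)=-\alpha yR=-\alpha s/R$.
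\end{proof}

\section{Soft walls and a priori estimates}\label{sec:soft}

Define $v$ on $[0,\infty)$ by $v(0)=v'(0)=0$ and $v''(y)=\min\{y,1\}$. One checks on $[0,1]$ and on $[1,\infty)$ that
\begin{equation}\label{eq:v}
v''\le(2v')^{1/2},\qquad v\le(v')^{3/2}+(v')^2,\qquad yv'\le3v .
\end{equation}
For $M\ge1$ put
\[
V(x)=Mv\big(\dist(x,I_R)\big),\qquad\Phi(\xi)=\tfrac N2\Tr V(X).
\]

For a $C^1$ function $f$ with bounded derivative and $e=\{i,j\}$, write $f_e=\sqrt Nf(X)_{ij}$. For a function $\kappa$ of two variables, let $\kappa(X)$ be the operator on matrices that multiplies the $(l,l')$ entry, in an eigenbasis of $X$, by $\kappa(\lambda_l,\lambda_{l'})$. Let $\iota$ be the isometric embedding of $\R^E$ into the matrices with $X=\sqrt{2/N}\,\iota\xi$. By the Daleckii--Krein formula, the Jacobian of $\xi\mapsto(f_e)_e$ is the symmetric operator
\[
J_f=\iota^*f^{[1]}(X)\iota,\qquad f^{[1]}(x,y)=\frac{f(x)-f(y)}{x-y}.
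\]
In particular $\partial_e\Phi=S_e:=\sqrt NV'(X)_{ij}$, and $0\le\nabla^2\Phi=J_{V'}\le M$.

For small $\eta>0$, let $\tilde\nu_\eta=\nu*\mathcal N(0,\eta)$, and let $\nu_\eta=e^{-W}\de x$ be the probability measure proportional to $e^{-\eta x^2/2}\tilde\nu_\eta$. The derivatives of the log-density of $\tilde\nu_\eta$ are given by cumulants of the law of $\xi$ conditioned on its noisy version. That law is log-concave with variance at most $\eta$. Hence
\[
\eta\le W''\le\eta+1/\eta,\qquad W'''\text{ is bounded}.
\]

Let $\rho$ be any of $\nu,\tilde\nu_\eta,\nu_\eta$. These densities are log-concave, at most $Ce^{-c|x|}$, and at least $c$ on $[-2c,2c]$, uniformly in small $\eta$. Define the free energy and the Gibbs measure
\[
\cF^\rho_N(M,R)=-\frac1n\log\int e^{-\Phi}\,\de\rho^{\otimes E},\qquad\pi\propto e^{-\Phi}\rho^{\otimes E}.
\]
The measure $\pi$ is log-concave and invariant under permutations of $\{1,\dots,N\}$. From now on $\E$ refers to $\pi$. As $M\to\infty$, the free energy increases to $\cF_N^\rho(\infty,R)=-n^{-1}\log\Pr(\operatorname{spec}X\subset I_R)$. The pressure is
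\begin{equation}\label{eq:pressure}
\Pi_N=-\partial_R\cF_N^\rho=\frac{N^2}{2n}\,\E\tau|V'(X)| .
\end{equation}

\begin{lemma}\label{lem:apriori}
Let $R_0\le R\le3$, with $R_0>0$, and let $N$ be large. With $C$ depending only on $\nu$ and $R_0$:
\begin{itemize}
\item[i)] $\cF_N^\rho$, $\Pi_N$ and $|\E S_e|$ are at most $C$;
\item[ii)] $\E e^{|\xi_e|/C}\le C$ and $\Var\xi_e\ge1/C$;
\item[iii)] $\E\tau V(X)\le CM^{-1/4}$ and $0\le\cF_N^\rho(\infty,R)-\cF_N^\rho(M,R)\le CM^{-1/4}$;
\item[iv)] $|\cF_N^{\nu_\eta}(\infty,R)-\cF_N^{\nu}(\infty,R)|\le C\eta^{1/8}$.
\end{itemize}
\end{lemma}

\begin{proof}
We use Pr\'ekopa's theorem that marginals of log-concave functions are log-concave.

i) Shift all entries by $y$, with $|y|\le c$. For $\delta\le c$, the shifted law dominates $2c\delta$ times the uniform law on $[-\delta,\delta]$. If $\delta$ is small, such uniform entries give $\|X\|\le R_0/2$ with probability at least $1/2$. So the free energy of the shifted model lies in $[0,C]$ for all $R\ge R_0/2$. It is convex in $(R,y)$ by Pr\'ekopa's theorem. Its derivatives $-\Pi_N$ and $\E S_e$ at $y=0$ are therefore bounded.

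ii) Let $\pi_e$ be the law of $\xi_e$. Superadditivity of relative entropy gives $\KL(\pi_e\|\rho)\le\cF_N^\rho\le C$. This bounds $\E|\xi_e|$ from above, and bounds the differential entropy of $\pi_e$, hence its variance, from below. Since $\pi_e$ is log-concave, Borell's lemma turns the first moment into an exponential moment.

iii) For a symmetric matrix $\theta$, the function $y\mapsto-\log\int e^{-\frac N2\Tr V(X+y\theta)}\de\rho^{\otimes E}$ is convex. Its second derivative at $0$ yields
\[
\tfrac N2\Var\Tr\big(\theta V'(X)\big)\le\E\Tr\big(\theta\,(V')^{[1]}(X)\theta\big).
\]
Sum over an orthonormal basis of symmetric matrices. Since $V''$ attains its maximum over any interval at an endpoint, $(V')^{[1]}(x,y)\le V''(x)+V''(y)$. We obtain
\[
\E\tau\big[(V'(X)-\E V'(X))^2\big]\le4\,\E\tau V''(X).
\]
The matrix $\E V'(X)$ has diagonal entries $\E\tau V'(X)$ and off-diagonal entries $\E S_e/\sqrt N$. So $\tau[(\E V'(X))^2]\le C$ by i).

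Put $\omega=|V'(X)|/M$, so that $\E\tau\omega\le C/M$. By \eqref{eq:v},
\[
M^2\,\E\tau\omega^2\le C+CM(\E\tau\omega)^{1/2}\le CM^{1/2}.
\]
Cauchy--Schwarz now gives $\E\tau\omega^{3/2}\le CM^{-5/4}$, and \eqref{eq:v} gives $\E\tau V(X)\le CM^{-1/4}$. Integrating $\partial_M\cF_N^\rho=\frac{N^2}{2nM}\E\tau V(X)$ over $[M,\infty)$ proves the second bound.

iv) Jensen's inequality and ii) show that $\cF_N^{\nu_\eta}$ and $\cF_N^{\tilde\nu_\eta}$ differ by at most $C\eta$. Since $\Phi\ge0$ and $\nabla^2\Phi\le M$, we have $|\nabla\Phi|^2\le2M\Phi$. Consequently
\[
\tfrac12\Phi(\xi)-\tfrac M2|z|^2\le\Phi(\xi+z)\le2\Phi(\xi)+M|z|^2 .
\]
Integrate over a Gaussian $z$ with covariance $\eta I$. For $M\eta\le1/2$ this gives
\[
\cF_N^\nu(M/2,R)-CM\eta\le\cF_N^{\tilde\nu_\eta}(M,R)\le\cF_N^\nu(2M,R)+CM\eta .
\]
Take $M=\eta^{-1/2}$ and apply iii).
\end{proof}

\section{Decoupling of entries and spectrum}\label{sec:dec}

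In this section $\rho=\nu_\eta$, and $\eta,M,R$ are fixed. Constants may depend on them. We have $\pi\propto e^{-U}$ with $U=\sum_eW(\xi_e)+\Phi$, and
\[
H:=\nabla^2U=\diag\big(W''(\xi_e)\big)+J_{V'},\qquad\eta\le H\le K,
\]
where $K$ does not depend on $N$.

\begin{proposition}\label{prop:dec}
Let $f\in C^1$ have bounded derivative, and let $g\in C^2$ have bounded first and second derivatives. As $N\to\infty$,
\begin{equation}\label{eq:dec}
\Cov\big(f_e,g(\xi_e)\big)=\frac{\Cov(f_e,\xi_e)\,\Cov\big(\xi_e,g(\xi_e)\big)}{\Var\xi_e}+o(1).
\end{equation}
\end{proposition}

The reason is that the two parts of $H$ are asymptotically free. To state this, let $\xi(t)$ be the stationary solution of $\de\xi=-\nabla U\,\de t+\sqrt2\,\de B$. Fix finitely many times and put $\zeta=(\xi(t_1),\dots,\xi(t_l))$.

By strong convexity, a Cameron--Martin shift of $B$ of norm one moves each $\xi(t)$ by at most $\eta^{-1/2}$. The Gaussian $L^p$ Poincar\'e inequality \cite{P} therefore gives, for $C^1$ functions $\Theta$ and $p\ge2$,
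\begin{equation}\label{eq:poinc}
\|\Theta(\zeta)-\E\Theta(\zeta)\|_{L^p}\le C_{p,l}\,\big\||\nabla\Theta(\zeta)|\big\|_{L^p}.
\end{equation}

Consider two unital algebras of operators on $\R^E$. Their elements are sequences indexed by $N$, and all bounds are uniform in $N$.
\begin{itemize}
\item[-] $\fA$ consists of the bounded $C^1$ operator-valued functions $A(\zeta)$ that are equivariant under permutations of $\{1,\dots,N\}$ and satisfy $\|A(\zeta)-A(\zeta')\|\le C|\zeta-\zeta'|/\sqrt N$.
\item[-] $\fB$ consists of the operators $\diag(\beta(\zeta_e))$, where $\beta\colon\R^l\to\R$ is bounded and $C^1$ with bounded gradient.
\end{itemize}
Put $\varphi(T)=n^{-1}\E\Tr T$, and call $T$ \emph{centred} if $\varphi(T)=0$.

\begin{lemma}\label{lem:free}
If $T$ is a product of centred elements taken alternately from $\fA$ and $\fB$, then $\varphi(T)\to0$.
\end{lemma}

The proof is in the Appendix.

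\begin{proof}[Proof of Proposition~\ref{prop:dec}]
Let $\mathcal H$ be the Hilbert space of functions of $\xi$ with values in the operators on $\R^E$, with inner product $\langle T,T'\rangle=\varphi(T^{\mathsf T}T')$. Let $\cL=-\Delta+\nabla U\cdot\nabla$ act entrywise. Put $\cM=\cL+H$, where $H$ acts by left multiplication. Then $\cM$ is self-adjoint and $\cM\ge\eta$.

The Helffer--Sj\"ostrand formula \cite{HS} states that
\[
\Cov(u,w)=\E\big[\nabla u\cdot(\cL+H)^{-1}\nabla w\big].
\]
It follows from $\nabla e^{-t\cL}w=e^{-t(\cL+H)}\nabla w$, which one obtains by differentiating the flow. Average it over $e$, and write $B_g=\diag(g'(\xi_e))$ and $\mathbf 1$ for the identity operator. The four quantities in \eqref{eq:dec} become, in order,
\[
\langle J_f,\cM^{-1}B_g\rangle,\quad\langle J_f,\cM^{-1}\mathbf 1\rangle,\quad\langle\mathbf 1,\cM^{-1}B_g\rangle,\quad\langle\mathbf 1,\cM^{-1}\mathbf 1\rangle .
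\]

Let $QT=T-\varphi(T)\mathbf 1$. This orthogonal projection commutes with $\cL$. Let $\cM_Q=\cL+QHQ$ on its range. The vector
\[
\cM^{-1}B_g-\frac{\langle\mathbf 1,\cM^{-1}B_g\rangle}{\langle\mathbf 1,\cM^{-1}\mathbf 1\rangle}\,\cM^{-1}\mathbf 1
\]
is orthogonal to $\mathbf 1$, and $Q\cM$ maps it to $QB_g$. It therefore equals $\cM_Q^{-1}QB_g$, and the error in \eqref{eq:dec} is exactly $\langle J_f,\cM_Q^{-1}QB_g\rangle$.

Expand
\[
\cM_Q^{-1}=\sum_{r\ge0}(\cL+K)^{-1}\big[Q(K-H)Q(\cL+K)^{-1}\big]^r,\qquad(\cL+K)^{-1}=\int_0^\infty e^{-Kt}e^{-t\cL}\de t .
\]
The series converges geometrically, with ratio at most $1-\eta/K$. By dominated convergence, it suffices to treat a fixed $r$ and fixed integration times. By the Markov property, the corresponding term is
\begin{equation}\label{eq:boolean}
\varphi\Big(Z_0\,Q\big(Z_1\,Q(Z_2\cdots Z_r\,Q(Z_{r+1})\cdots)\big)\Big).
\end{equation}
Here $Z_0=J_f$, $Z_1=\dots=Z_r=K-H$ and $Z_{r+1}=B_g$ are evaluated along the stationary process at increasing times, and $Q$ subtracts $\varphi(\cdot)\mathbf 1$ as before.

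We may assume that $J_f$ and $J_{V'}$ belong to $\fA$. Indeed, replace the bounded continuous kernel $f^{[1]}$ by a smooth compactly supported kernel $\kappa$, with the same bound, that is uniformly close to it on a large square. Since $\E\tau X^2\le C$, the operator $\iota^*\kappa(X)\iota$ is as close to $J_f$ in $\mathcal H$ as we wish, uniformly in $N$. It lies in $\fA$, because $\kappa(X)$ is a Fourier integral of the maps $Z\mapsto e^{ipX}Ze^{ip'X}$, and $\|X(\xi)-X(\xi')\|\le\sqrt{2/N}\,|\xi-\xi'|$. The same applies to $V'$. All factors in \eqref{eq:boolean} are bounded operators, so the replacement changes it by an arbitrarily small amount.

Let $\mathfrak W$ consist of the finite linear combinations, with bounded coefficients, of alternating centred products whose last factor lies in $\fB$. By Lemma~\ref{lem:free}, $\varphi\to0$ on $\mathfrak W$. Splitting each new factor into its mean and its centred part shows that
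\[
\fA\,\mathfrak W\subset\mathfrak W,\qquad\fB\,\mathfrak W\subset\mathfrak W+\R\mathbf 1 .
\]
In the first inclusion no multiple of $\mathbf 1$ appears, because an element of $\fA$ cannot absorb the last factor.

Now $Q(Z_{r+1})\in\mathfrak W$. Working outwards in \eqref{eq:boolean}, the result of each $Q$ lies in $\mathfrak W$ up to an operator of norm $o(1)$. Since $Z_0\in\fA$, so does the whole product. Hence \eqref{eq:boolean} tends to $0$.
\end{proof}

\section{Proof of Theorems~\ref{thm:rate} and~\ref{thm:third}}\label{sec:proof}

Fix $R\in(0,3]$ and take $\rho=\nu_\eta$. We let $N\to\infty$, then $M\to\infty$, then $\eta\to0$, passing to subsequences as needed. We will show that every iterated limit produces an equilibrium at $R$, and that $\Pi_N$ tends to $\alpha s/R$.

\subsection{The large $N$ limit}

Put
\[
m_N=\E\xi_e,\quad s_N=\Var\xi_e,\quad h_N=\E S_e,\quad
\alpha_N=\frac{\Cov(S_e,\xi_e)}{s_N},\quad\gamma_N=\frac{\Cov(W'(\xi_e),\xi_e)}{s_N}.
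\]
Note that $\eta\le\gamma_N\le K$. Integration by parts gives
\begin{equation}\label{eq:ibp}
\E g'(\xi_e)=\E\big[g(\xi_e)\,(W'(\xi_e)+S_e)\big].
\end{equation}
With $g=1$ we get $\E W'(\xi_e)=-h_N$, and with $g(x)=x-m_N$ we get $(\alpha_N+\gamma_N)s_N=1$.

By Lemma~\ref{lem:apriori}, we may assume that these five numbers converge to $m,s,h,\alpha,\gamma$. We may also assume that the law of $\xi_e$ converges to some $\lambda$, with mean $m$ and variance $s$, and that the mean spectral measure of $X$ converges to some $\mu$.

\paragraph{The entries.} Take $g\in C_c^\infty$ in \eqref{eq:ibp}, and apply Proposition~\ref{prop:dec} with $f=V'$. In the limit,
\[
\int g'\,\de\lambda=\int g\,\big(W'+h+\alpha(x-m)\big)\de\lambda .
\]
So $\lambda$ has the form \eqref{eq:tilt}, with $\nu_\eta$ in place of $\nu$.

\paragraph{The mean.} Let $u=N^{-1/2}(1,\dots,1)^{\mathsf T}$ and $Y=X-\E X$. Then
\[
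X=Y+m_N\sqrt N\,uu^{\mathsf T}-m_N/\sqrt N .
\]
As $\pi$ is $\eta$-strongly log-concave, $\pi(|x^{\mathsf T}Yx|>y)\le2e^{-\eta Ny^2/4}$ for each unit vector $x$. A union bound over a $1/4$-net of size $9^N$ shows that $\|Y\|$ is bounded in every $L^p$, and is at most $C_\eta$ with probability tending to one. The constant $C_\eta$ does not depend on $M$.

A rank-one perturbation does not change the limiting spectral measure. So $\mu$ is also the limit for $Y$. It is supported in $[-C_\eta,C_\eta]$, with mean $0$ and variance $s$.

The spectral theorem gives
\[
\big|u^{\mathsf T}V'(X)u-V'(m_N\sqrt N)\big|\le M\big|(X-m_N\sqrt N)u\big|\le M\|Y\|+o(1).
\]
On the other hand, $\E\,u^{\mathsf T}V'(X)u=\E\tau V'(X)+(N-1)h_N/\sqrt N$. Dividing by $\sqrt N$, we find
\begin{equation}\label{eq:hm}
h=M\max\{m,0\}\quad(k=1),\qquad h=Mm\quad(k=2).
\end{equation}

\paragraph{The spectrum.} Let $f(x)=(z-x)^{-1}$ with $z\notin\R$, and put $G(z)=\int f\,\de\mu$. Integration by parts gives
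\begin{equation}\label{eq:SD}
\E\,\partial_ef_e=\E[f_eS_e]+\E[f_eW'(\xi_e)].
\end{equation}
By \eqref{eq:poinc}, the diagonal entries of $f(X)$ and $V'(X)$ have variance $O(1/N)$. By symmetry their means are $\E\tau f(X)$ and $\E\tau V'(X)$. We take the three terms of \eqref{eq:SD} in turn.

First, $\partial_ef_e=f(X)_{ii}f(X)_{jj}+f(X)_{ij}^2$, and $\E|f(X)_{ij}|^2=O(1/N)$. So the left side tends to $G(z)^2$.

Second, averaging over $e$ gives
\[
\E[f_eS_e]=\frac{N^2}{2n}\,\E\big[\tau(fV')(X)-f(X)_{11}V'(X)_{11}\big]\longrightarrow\int f\,(V'-\bar V)\,\de\mu,\qquad\bar V=\int V'\de\mu .
\]

Third, $\E f_e=O(N^{-1/2})$, because $u^{\mathsf T}f(X)u$ and $f(X)_{11}$ are bounded. Apply Proposition~\ref{prop:dec} with $g=W'$ to the real and imaginary parts of $f$:
\[
\E[f_eW'(\xi_e)]=\gamma_N\Cov(f_e,\xi_e)+o(1)=\gamma_N\frac{N^2}{2n}\,\E\tau\big(f(X)Y\big)+o(1).
\]
The difference $f(X)-f(Y)$ is a bounded rank-one matrix plus a matrix of norm $O(N^{-1/2})$. So this term tends to $\gamma\int xf\,\de\mu$.

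Altogether,
\begin{equation}\label{eq:loopsoft}
G(z)^2=\int\frac{V'(x)-\bar V+\gamma x}{z-x}\,\de\mu(x).
\end{equation}
The coefficient of $z^{-2}$ gives $\int xV'\de\mu=1-\gamma s$. The bound on $\E\tau X^2$ lets us pass to the limit in \eqref{eq:pressure}. Thus
\begin{equation}\label{eq:virial}
\alpha s=\int xV'\,\de\mu\ge0,\qquad\Pi_N\to\int|V'|\,\de\mu .
\end{equation}

\subsection{The hard-wall limit}

Let $M\to\infty$. We keep the same letters for the limits. By Lemma~\ref{lem:apriori} and $(\alpha+\gamma)s=1$, the five parameters stay bounded, with $s\ge1/C$ and $\gamma\ge\eta$. By \eqref{eq:hm}, the limit satisfies $m\in\fm$. If $k=1$, it also satisfies $h\ge0$ and $hm=0$.

The measures $\mu$ have a common compact support, so their limit has mean $0$ and variance $s$. By Lemma~\ref{lem:apriori} and \eqref{eq:v},
\[
\int|V'|\,\de\mu\le C,\qquad\int\dist(x,I_R)\,|V'|\,\de\mu\le3\int V\de\mu\le CM^{-1/4}.
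\]
Hence the limiting $\mu$ is supported in $I_R$, and $V'\mu\to p_+\delta_R-p_-\delta_{-R}$. Here $p_\pm\ge0$, and $p_-=0$ if $k=1$. By \eqref{eq:virial}, the limiting pressure is
\begin{equation}\label{eq:plim}
p_++p_-=\alpha s/R .
\end{equation}
Equation \eqref{eq:loopsoft} becomes
\begin{equation}\label{eq:loop}
G^2=(\gamma z-p_++p_-)G-\gamma+\frac{p_+}{z-R}-\frac{p_-}{z+R}.
\end{equation}
The pressure on each wall is thus a residue of $G^2$, as in the electrostatic argument of \cite{CFLV}.

\begin{lemma}\label{lem:loop}
Let $\mu$ be a compactly supported probability measure on $I_R$, with mean $0$ and variance $s$. Suppose that it satisfies \eqref{eq:loop} with $\gamma>0$ and $p_\pm$ as above. Then either $\gamma s=1$ and $s\le R^2/4$, or there is $t\in(0,1)$ with $s=R^2b(t)$ and $1-\gamma s=a(t)$.
\end{lemma}

The proof is in the Appendix. Since $1-\gamma s=\alpha s$, in both cases $s\le R^2b(0)$ and \eqref{eq:E2} holds.

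Now let $\eta\to0$. Relations \eqref{eq:E2} and \eqref{eq:plim}, and the conditions on $(h,m)$, pass to the limit. The measures $\lambda$ have uniformly exponential tails, by Lemma~\ref{lem:apriori}\,ii). The densities of $\nu_\eta$ converge to that of $\nu$ boundedly and almost everywhere. So the limiting $\lambda$ has the form \eqref{eq:tilt}, with mean $m$ and variance $s$. Lemma~\ref{lem:tilt} gives \eqref{eq:E1} and $s\le1$.

We have produced an equilibrium at every $R\le3$, and for $R\ge2$ the pair $(0,1)$ is one. By Lemma~\ref{lem:equil}, the equilibrium does not depend on the subsequences. Therefore
\begin{equation}\label{eq:pconv}
\lim_{\eta\to0}\ \limsup_{M\to\infty}\ \limsup_{N\to\infty}\ \Big|\Pi_N-\frac{\alpha(R)s(R)}R\Big|=0 .
\end{equation}

\subsection{The work done by the walls}

For $0<R<3$,
\[
\cF_N^{\nu_\eta}(M,R)=\cF_N^{\nu_\eta}(M,3)+\int_R^3\Pi_N(r)\,\de r .
\]
By Lemma~\ref{lem:apriori}, replacing both free energies by $\cF_N^\nu(\infty,\cdot)$ costs at most $C(M^{-1/4}+\eta^{1/8})$. Also $\cF_N^\nu(\infty,3)\to0$, because $\|X\|\to2$. The integrand is uniformly bounded, so \eqref{eq:pconv} and Fatou's lemma give
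\[
\lim_{N\to\infty}\cF_N^\nu(\infty,R)=\int_R^3\alpha(r)s(r)\,\frac{\de r}r=2F(R),
\]
where the last step is Lemma~\ref{lem:equil}. Since $n\sim N^2/2$, this proves Theorem~\ref{thm:rate} for $R<3$. For $R\ge3$ both sides of \eqref{eq:rate} are zero.

Lemma~\ref{lem:equil} also gives all of Theorem~\ref{thm:third} except \eqref{eq:cubic}. Put $\varepsilon=2-R$. Solving $b(t)=R^{-2}$ gives $1-t=k\varepsilon/2+O(\varepsilon^2)$, and hence
\[
\chi(R^{-2})=O(\varepsilon^2),\qquad\Psi(R^{-2})=\frac k{12}\varepsilon^3+O(\varepsilon^4).
\]
The choice $s=1$ gives $2F(R)\le\Psi(R^{-2})$. Conversely, for $s\le1$, \eqref{eq:Llow} and the convexity of $\Psi$ give
\[
\Lambda(s)+\Psi(s/R^2)\ge\Psi(R^{-2})+c(1-s)^2-\frac{\chi(R^{-2})}{2R^2}(1-s)\ge\Psi(R^{-2})-C\varepsilon^4 .
\]
This proves \eqref{eq:cubic}.\qed

\appendix
\section{Proofs of lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:free}]
Call an operator $T$ \emph{small} if $\max_{e,e'}|T_{ee'}|$ is $O(N^{-1/2+\delta})$ in $L^p$ for all $p<\infty$ and $\delta>0$. There are at most $N^4$ entries and $p$ is arbitrary, so it suffices to bound each entry uniformly in this way. We show by induction on $r\ge0$ that
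\[
T=A_0B_1A_1\cdots B_rA_r
\]
is small whenever the $A_j\in\fA$ and $B_j\in\fB$ are centred.

\emph{Fluctuations.} Differentiate $T_{ee'}$ with respect to $\zeta$. Each factor $A_j$ contributes a gradient of norm $O(N^{-1/2})$. For $B_j=\diag(\beta_j(\zeta_d))$, write $T=T'B_jT''$. Its contribution has components $T'_{ed}\,\nabla\beta_j(\zeta_d)\,T''_{de'}$, for $d\in E$. Their Euclidean norm is at most $C\max_d|T'_{ed}|\,\|T''\|$, and $T'$ is small by induction. So \eqref{eq:poinc} gives the required bound on $T_{ee'}-\E T_{ee'}$.

\emph{Off-diagonal means.} We have $\sum_{e'}|\E T_{ee'}|^2\le C$. The number $\E T_{ee'}$ is constant on the orbits of the permutations that fix $e$. For $N\ge5$, each orbit in $E\setminus\{e\}$ has at least $N-2$ elements. Hence $\E T_{ee'}=O(N^{-1/2})$ for $e'\ne e$.

\emph{Diagonal means.} By symmetry $\E T_{ee}=\varphi(T)$, which is zero if $r=0$. For $r\ge1$, write $A_rA_0=c\mathbf 1+A'$ with $A'\in\fA$ centred. Cyclicity of the trace gives
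\[
\varphi(T)=\varphi\big(B_1[A_1B_2\cdots B_rA']\big)+c\,\varphi\big(B_1A_1\cdots A_{r-1}B_r\big).
\]
The bracket is small by induction, and $B_1$ is bounded and diagonal. So the first term is $O(N^{-1/2+\delta})$. The second term is $c\,\varphi(B_1)=0$ if $r=1$. If $r\ge2$, it is bounded like the first, because $A_1B_2\cdots A_{r-1}$ is small. This completes the induction.

Any alternating centred product is either a single element of $\fB$, or a small operator with at most one bounded diagonal factor on each side. In both cases $\varphi\to0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:loop}]
Put $\ell(z)=\gamma z-p_++p_-$ and $y=\ell-2G$. Then $y$ is analytic off the support of $\mu$, $y\sim\gamma z$ at infinity, and
\[
y^2=\ell^2-4\gamma+\frac{4p_+}{z-R}-\frac{4p_-}{z+R}.
\]
If $p_+>0$, then $G\to+\infty$ as $z\downarrow R$. So $y$ changes sign on $(R,\infty)$, and $y^2$ has a double zero $z_+>R$. In the same way, $p_->0$ produces a double zero $z_-<-R$.

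\emph{No active wall.} If $p_+=p_-=0$, then $\mu$ is the centred semicircle law with variance $s=1/\gamma$. Its support lies in $I_R$, so $s\le R^2/4$.

\emph{One active wall.} If $p_+>0=p_-$, then
\[
y^2=\gamma^2(z-z_+)^2\,\frac{z-R+4r}{z-R}
\]
for some real $r$. We have $r>0$, because $y^2\to+\infty$ as $z\downarrow R$. By Stieltjes inversion, $\mu$ has density
\[
\frac\gamma{2\pi}(z_+-x)\sqrt{\frac{x-R+4r}{R-x}}\qquad\text{on }(R-4r,R).
\]
Substitute $x=R-2r(1+w)$ and put $t=\gamma r^2$. As $\mu$ has mass one, the density of $w$ is
\[
\frac{(1-w)(1+t+2tw)}{\pi\sqrt{1-w^2}}=\frac{1-(1-t)T_1(w)-tT_2(w)}{\pi\sqrt{1-w^2}} .
\]
The condition $z_+>R$ means $t<1$. By orthogonality of the $T_j$, the mean of $\mu$ is $R-r(1+t)$ and its variance is $r^2q$. Hence
\[
R=r(1+t),\qquad s=\frac{R^2q}{(1+t)^2},\qquad1-\gamma s=1-tq=(1-t)^2(1+t).
\]
This is the claim for $k=1$. The left edge is $r(t-3)<-R$, so this case cannot occur for $k=2$. Neither can its mirror image.

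\emph{Two active walls.} If $p_+,p_->0$, then $y^2=\gamma^2(z-z_+)^2(z-z_-)^2/(z^2-R^2)$, and $\mu$ has density
\[
\frac{\gamma(z_+-x)(x-z_-)}{2\pi\sqrt{R^2-x^2}}\qquad\text{on }(-R,R).
\]
Mean zero forces $z_-=-z_+$. With $t=\gamma R^2/4$, the density is $(1-tT_2(x/R))/\big(\pi\sqrt{R^2-x^2}\big)$, and $z_+>R$ means $t<1$. Therefore $s=R^2(2-t)/4$ and $1-\gamma s=(1-t)^2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGH} F. Augeri, A. Guionnet and J. Husson, Large deviations for the largest eigenvalue of sub-Gaussian matrices, Comm. Math. Phys. 383 (2021).
\bibitem{BY} Z. D. Bai and Y. Q. Yin, Necessary and sufficient conditions for almost sure convergence of the largest eigenvalue of a Wigner matrix, Ann. Probab. 16 (1988).
\bibitem{BG} G. Ben Arous and A. Guionnet, Large deviations for Wigner's law and Voiculescu's non-commutative entropy, Probab. Theory Related Fields 108 (1997).
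\bibitem{BC} C. Bordenave and P. Caputo, A large deviation principle for Wigner matrices without Gaussian tails, Ann. Probab. 42 (2014).
\bibitem{CDG} N. A. Cook, R. Ducatez and A. Guionnet, Full large deviation principles for the largest eigenvalue of sub-Gaussian Wigner matrices, arXiv:2302.14823.
\bibitem{CFLV} F. D. Cunden, P. Facchi, M. Ligab\`o and P. Vivo, Third-order phase transition: random matrices and screened Coulomb gas with hard walls, J. Stat. Phys. 175 (2019); arXiv:1810.12593.
\bibitem{DM} D. S. Dean and S. N. Majumdar, Extreme value statistics of eigenvalues of Gaussian random matrices, Phys. Rev. E 77 (2008).
\bibitem{EX} L. Erd\H os and Y. Xu, Small deviation estimates for the largest eigenvalue of Wigner matrices, Bernoulli 29 (2023).
\bibitem{FMWW} Z. Fan, T. Misiakiewicz, L. Wang and G. G. Wen, Dynamical mean-field limit and replica-symmetric free energy for the orthogonally-invariant SK model, arXiv:2607.10102.
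\bibitem{FMNS} M. F\'evrier, M. Mastnak, A. Nica and K. Szpojankowski, Using Boolean cumulants to study multiplication and anti-commutators of free random variables, Trans. Amer. Math. Soc. 373 (2020).
\bibitem{G} A. Guionnet, Rare events in random matrix theory, Proceedings of the International Congress of Mathematicians 2022.
\bibitem{GH} A. Guionnet and J. Husson, Large deviations for the largest eigenvalue of Rademacher matrices, Ann. Probab. 48 (2020).
\bibitem{GS} A. Guionnet and D. Shlyakhtenko, Free diffusions and matrix models with strictly convex interaction, Geom. Funct. Anal. 18 (2009).
\bibitem{GZ} A. Guionnet and O. Zeitouni, Concentration of the spectral measure for large matrices, Electron. Commun. Probab. 5 (2000).
\bibitem{HS} B. Helffer and J. Sj\"ostrand, On the correlation for Kac-like models in the convex case, J. Stat. Phys. 74 (1994).
\bibitem{MS} S. N. Majumdar and G. Schehr, Top eigenvalue of a random matrix: large deviations and third order phase transition, J. Stat. Mech. (2014), P01012.
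\bibitem{OW} M. Opper and O. Winther, Expectation consistent approximate inference, J. Mach. Learn. Res. 6 (2005).
\bibitem{P} G. Pisier, Probabilistic methods in the geometry of Banach spaces, in Lecture Notes in Math. 1206, Springer (1986).
\bibitem{WZ} S. Wang and Q. Zeng, Lower tail large deviations of the extreme eigenvalue of beta-ensembles, arXiv:2611.41242.
\end{thebibliography}

\end{document}
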